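# Exotic blow-up for the quintic wave equation, by solving sideways

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short, elementary proof of the theorem of Donninger, Huang, Krieger and Schlag on type II blow-up with an oscillating rate for $u_{tt}-\Delta u=u^5$ in $\mathbb R^3$. We prescribe the solution on the axis $r=0$ and use $r$, rather than $t$, as the evolution variable. The proof consists of two contractions in weighted supremum norms, both based on d'Alembert's formula. It applies to a much larger class of rates, and it answers a question of those authors.

## 1. Introduction

We consider radial solutions of
$$u_{tt}-\Delta u=u^5,\qquad x\in\mathbb R^3,\quad r=|x|. \tag{1}$$
An *energy solution* on an interval $I$ is a function $u\in L^5_{\rm loc}(I;L^{10})$ with $(u,u_t)\in C(I;\dot H^1\times L^2)$ that satisfies Duhamel's formula. Its energy is
$$E(u,u_t)=\int\Big(\tfrac12u_t^2+\tfrac12|\nabla u|^2-\tfrac16u^6\Big)dx .$$
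The function $W(r)=(1+r^2/3)^{-1/2}$ is a stationary solution. Given a scaling law $\lambda(t)>0$, we write
$$U(t,r)=\lambda(t)^{1/2}W(\lambda(t)r),\qquad \mathcal E(v)=|\nabla v|^2+v_t^2+v^6 .$$

### Known results

Krieger, Schlag and Tataru [KST] constructed solutions that blow up like $U$ as $t\to0^+$, with $\lambda(t)=t^{-1-\nu}$ and $\nu>\frac12$. Krieger and Schlag [KS] extended this to all $\nu>0$. Donninger, Huang, Krieger and Schlag obtained rates that are not pure powers.

**Theorem A** ([DHKS, Theorem 1.1]). *Let $\nu>3$, $|\varepsilon_0|\ll1$, $\delta>0$, and*
$$\lambda(t)=t^{-1-\nu}\exp(-\varepsilon_0\sin(\log t)). \tag{2}$$
*There is a radial energy solution of (1) that blows up precisely at $r=t=0$ and satisfies*
$$\lim_{t\to0^+}\int_{|x|<t}\mathcal E(u-U)\,dx=0,\qquad \int_{|x|\ge t}\mathcal E(u)\,dx<\delta\quad\text{for all small }t>0 .$$
*In particular, its energy can be chosen arbitrarily close to $E(W,0)$.*

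The proof in [DHKS] first builds an approximate solution from two corrections, the second being an infinite series. It then passes to the distorted Fourier transform of the linearized operator and shows that a high power of a certain singular integral operator is small. It relies on spectral theory and nonlinear estimates from [KST] and [DK]. I know of no other proof of Theorem A. Recent accounts of the known constructions are in the introductions of [Sh] and [CHS].

### The result

We assume that $\lambda$ is positive and $C^2$ for small $t>0$, and that for some $\beta\in(\frac12,1)$ the function $a=\lambda^{-1/2}$ satisfies
$$\lim_{t\to0^+}a(t)=0,\qquad |a''(t)|\le C\,t^{\beta-2}\quad\text{for small }t>0. \tag{H}$$

**Theorem B.** *Assume (H). For every sufficiently small $T>0$ there is a radial energy solution $u$ of (1) on $(0,T)$ with the following properties. The constant $C$ is independent of $T$ and of $t\in(0,T)$.*

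1. $\displaystyle\int_{|x|<t}\mathcal E(u-U)\,dx\le C\,t^{2\beta-1}$.
2. $\displaystyle\int_{|x|\ge t}\mathcal E(u)\,dx\le C\,T^{2\beta-1}$.
3. $|E(u,u_t)-E(W,0)|\le C\,T^{2\beta-1}$.
4. *The solution blows up precisely at $r=t=0$. Namely, $u(t,0)=\lambda(t)^{1/2}\to\infty$, and $(u,u_t)$ is bounded in $\dot H^1\times L^2$ but has no limit there as $t\to0$. On the other hand, $u$ continues through $t=0$ as a locally Lipschitz solution in $\{|x|>|t|\}$, and $\nabla_{t,x}u(t)$ converges in $L^2(|x|>r_0)$ as $t\to0$ for every $r_0>0$.*

**Theorem B contains Theorem A.** For the law (2),
$$a(t)=t^{(1+\nu)/2}\exp\big(\tfrac{\varepsilon_0}{2}\sin(\log t)\big),\qquad |a''(t)|\le C\,t^{(1+\nu)/2-2}.$$
So (H) holds with $\beta=\min(\frac34,\frac{1+\nu}2)$. It remains to choose $T$ with $CT^{2\beta-1}<\delta$.

### What is new

The main novelty is the proof. It needs no refined approximate solution, spectral theory, Fourier analysis, Strichartz estimates, modulation or compactness. The statement is also stronger than Theorem A.

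- The law (2) is allowed for **all $\nu>0$ and all $\varepsilon_0\in\mathbb R$**. Taking $\varepsilon_0=0$ gives energy solutions with the rates of [KST] and [KS].
- After their Theorem 1.1, the authors of [DHKS] ask whether $\lambda(t)=t^{-1-\nu(t)}$ is possible with $\nu(t)$ not asymptotically constant. It is. For $\nu(t)=2+\sin(\log t)$ we have $a\le t$ and $|a''|\le Ct^{-1}\log^2t$ for small $t$, so (H) holds.
- Rates faster than every power, such as $\lambda(t)=e^{1/t}$, also satisfy (H).

Like Theorem A, Theorem B is a statement in the energy class. The proof in [DHKS] also yields $H^{5/4}$ regularity of the correction, which is not part of Theorem A and is not discussed here.

### The idea

The function $w=ru$ solves a wave equation in $1+1$ dimensions, where the roles of $t$ and $r$ can be exchanged. We impose the Cauchy data
$$w(t,0)=0,\qquad w_r(t,0)=\lambda(t)^{1/2}\qquad(t>0)$$
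on the axis, and solve in the direction of increasing $r$. These data determine the solution exactly in the light cone $r\le t$, and the blow-up rate is built into them.

The negative eigenvalue and the zero resonance of the linearized operator play no role in this evolution. The potential $5U^4$ is large only for $r\lesssim1/\lambda$. Crossing that layer costs a bounded factor, as in Gronwall's inequality. Outside the cone we solve a characteristic problem with small data.

The profile $U$, and the use of corrections vanishing to second order on the axis, come from [KST] and [DHKS]. Solving a one-dimensional wave equation sideways is classical in control theory; see [Z] and [SZ]. Our exponential weight is a variant of Bielecki's [B], and Lemma 1 uses Glaeser's argument [G].

Besides the contraction principle, we use only the following textbook fact.

**(L)** If $(v,v_t)\in C(I;\dot H^1\times L^2)$ and $v_{tt}-\Delta v=f\in L^1_{\rm loc}(I;L^2)$ in distributions, then $v$ satisfies Duhamel's formula, and $\frac{d}{dt}\frac12\int|\nabla_{t,x}v|^2dx=\int fv_t\,dx$.

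## 2. Preliminaries

Constants in $\lesssim$ depend only on the function $\lambda$ and on $\beta$, never on $T$. We use the null coordinates
$$p=\frac{r+t}2,\qquad q=\frac{r-t}2,\qquad \partial_p=\partial_r+\partial_t,\qquad \partial_q=\partial_r-\partial_t .$$
For a function $F(t,r)$, we write $F[p,q]=F(p-q,p+q)$ for its value at the point with null coordinates $(p,q)$. For $r>0$ and $w=ru$, equation (1) becomes
$$\partial_qw_p=w_{rr}-w_{tt}=-\frac{w^5}{r^4}. \tag{3}$$
Since $W$ is stationary, $(rU)_{rr}=-rU^5$.

**Lemma 1.** *There is a constant $A$ such that, for small $t>0$ and all $r\ge0$,*
$$a\lesssim t^\beta,\qquad |a'|\lesssim t^{\beta-1}, \tag{4}$$
$$rU+r|(rU)_r|\lesssim t^\beta,\qquad |rU_t|\lesssim t^{\beta-1},\qquad |rU_{tt}|\le A\,t^{\beta-2}. \tag{5}$$

*Proof.* Integrate $a''$ from $t$ to a fixed time, and then integrate $a'$ from $0$ to $t$. This gives (4).

Since $a>0$, Taylor's formula gives, for $0<\tau\le t/2$,
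$$0<a(t\pm\tau)\le a(t)\pm\tau a'(t)+Ct^{\beta-2}\tau^2 .$$
Hence $|a'|\le a/\tau+Ct^{\beta-2}\tau$. Take $\tau=c\,(a\,t^{2-\beta})^{1/2}$. By (4), this is at most $t/2$ if $c$ is a small constant. We obtain
$$a'^2/a\lesssim t^{\beta-2}. \tag{6}$$

Now put $R=\lambda r=r/a^2$, $Q(R)=RW(R)$ and $P=Q-2RQ'$. Then
$$rU=aQ,\qquad r(rU)_r=aRQ',\qquad rU_t=a'P,\qquad rU_{tt}=a''P-2\frac{a'^2}{a}RP' .$$
Since $Q'=(1+R^2/3)^{-3/2}$, the functions $Q$, $RQ'$, $P$ and $RP'$ are bounded. So (5) follows from (H), (4) and (6). ∎

From now on $T\le\frac12$ is so small that Lemma 1 holds for $0<t\le2T$.

## 3. Inside the cone

We work on the following triangle, from which the vertex $(0,0)$ has been removed:
$$K=\{(t,r):\ 0\le r\le t,\ \ 0<t+r\le2T\}.$$
For $(t,r)\in K$, the triangle
$$\Gamma(t,r)=\{(s,\rho):\ 0\le\rho\le r,\ \ |s-t|\le r-\rho\}$$
lies in $K\cup\{(0,0)\}$.

Let $F$ be continuous on $K$ with $F=O(t^{\beta-2})$. Then $F$ is integrable on $K$, and the sideways d'Alembert formula
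$$SF(t,r)=\frac12\iint_{\Gamma(t,r)}F(s,\rho)\,ds\,d\rho=\int_{-q}^{p}\int_{-p'}^{q}F[p',q']\,dq'\,dp'$$
defines a continuous function on $K$. Differentiating gives
$$\partial_pSF=\int_0^rF(t+r-\rho,\rho)\,d\rho,\qquad \partial_qSF=\int_0^rF(t-r+\rho,\rho)\,d\rho,\qquad \partial_q\partial_pSF=F. \tag{7}$$
The first and third formulas hold, and define continuous functions, on all of $K$, including the edge $r=t$. The same is true of the second for $r<t$.

The operator $S$ preserves positivity. Substitute $s=t+ry$ and use $t+ry\ge t(1-|y|)$ to get
$$S(t^{\beta-2})=\frac{r^2}2\int_{-1}^1(1-|y|)(t+ry)^{\beta-2}\,dy\le\frac{r^2t^{\beta-2}}{\beta}\le2r^2t^{\beta-2}. \tag{8}$$

Define the weight
$$\omega(t,r)=t^{\beta-2}\exp\big(20\min\{\lambda(t)r,\,60\}\big).$$
It satisfies $t^{\beta-2}\le\omega\lesssim t^{\beta-2}$. The following lemma is the key estimate.

**Lemma 2.** *If $T$ is small, then $U^4\,S\omega\le\omega/200$ on $K$.*

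*Proof.* Fix $(t,r)\in K$ and let $R=\lambda(t)r$.

*Case $R\ge60$.* The exponential factor in $\omega$ takes its maximal value at $(t,r)$. So (8) gives $S\omega\le2r^2\omega$ at this point. Also $r^2U^4=R^2W(R)^4\le9/R^2\le1/400$. The claim follows.

*Case $R\le60$.* For $(s,\rho)\in\Gamma(t,r)$ we have $|s-t|\le r\le60\,a(t)^2$. By (4),
$$\Big|\frac st-1\Big|\lesssim T^{2\beta-1},\qquad \Big|\frac{\lambda(t)}{\lambda(s)}-1\Big|=\frac{|a(s)^2-a(t)^2|}{a(t)^2}\le60\sup_{(0,2T]}|2aa'|\lesssim T^{2\beta-1}.$$
Since $\lambda(t)\rho\le60$, it follows that $\lambda(s)\rho=\lambda(t)\rho+O(T^{2\beta-1})$. So for small $T$ we have
$$\omega(s,\rho)\le2t^{\beta-2}e^{20\lambda(t)\rho}\qquad\text{on }\Gamma(t,r).$$
Therefore
$$S\omega(t,r)\le2t^{\beta-2}\int_0^r(r-\rho)\,e^{20\lambda(t)\rho}\,d\rho\le\frac{2t^{\beta-2}e^{20R}}{(20\lambda(t))^2}=\frac{\omega(t,r)}{200\,\lambda(t)^2}.$$
Since $U^4\le\lambda(t)^2$, the claim follows. ∎

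**Proposition 3.** *If $T$ is small, there is a continuous function $F$ on $K$ with $|F|\lesssim t^{\beta-2}$ such that, with $h=SF$, the function $w=rU+h$ solves (3) in $K\cap\{r>0\}$. Moreover,*
$$|h|\lesssim r^2t^{\beta-2},\qquad |h_p|\lesssim t^{\beta-1},\qquad |h_q|\lesssim(t-r)^{\beta-1}. \tag{9}$$

*Proof.* By (7) and $(rU)_{rr}=-rU^5$, it suffices to solve
$$F=\Phi(F):=rU_{tt}-r\Big[\Big(U+\frac{SF}{r}\Big)^5-U^5\Big].$$
We use the Banach space of continuous functions on $K$ with finite norm $\|F\|=\sup_K|F|/\omega$. By (5), $\|\Phi(0)\|\le A$.

If $\|F\|\le2A$, then (8) gives $|SF|/r\lesssim rt^{\beta-2}\le t^{\beta-1}$. In particular $SF/r$ extends continuously by $0$ to the axis, so $\Phi(F)$ is continuous on $K$.

Let $\|F_1\|,\|F_2\|\le2A$. We use the inequalities $|x^5-y^5|\le5\max(x^4,y^4)|x-y|$ and $(x+y)^4\le8(x^4+y^4)$. They give
$$|\Phi(F_1)-\Phi(F_2)|\le\big(40\,U^4+Ct^{4\beta-4}\big)\,S\omega\;\|F_1-F_2\|.$$
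Apply Lemma 2 to the first term. For the second, use $S\omega\lesssim t^2\omega$, which follows from (8). The result is
$$\|\Phi(F_1)-\Phi(F_2)\|\le\big(\tfrac15+C'T^{4\beta-2}\big)\|F_1-F_2\|\le\tfrac12\|F_1-F_2\|$$
for small $T$, because $\beta>\frac12$.

Thus $\Phi$ maps the closed ball of radius $2A$ into itself and has a fixed point $F$ there. The first bound in (9) follows from (8). The other two follow from (7) and $\int_y^\infty s^{\beta-2}ds\lesssim y^{\beta-1}$. ∎

## 4. Outside the cone

For $y>0$ put
$$m(y)=\min(y,T)^\beta,\qquad k(y)=m(y)/y .$$
The function $m$ is nondecreasing and $m(y)\le y^{1/2}$. The function $k$ is decreasing and $k(y/2)\le2k(y)$. Moreover,
$$\int_0^\infty k^2\,dy\lesssim T^{2\beta-1},\qquad \int_0^\infty\frac{m(\rho)^4}{\rho^3}\,d\rho\lesssim T^{4\beta-2},\qquad \int_y^\infty\frac{m(\rho)^5}{\rho^4}\,d\rho\lesssim k(y). \tag{10}$$
The first two bounds are direct integrations. For the third, use $m(\rho)^4\le\rho^2$ and $m(\rho)\le m(y)(\rho/y)^\beta$ for $\rho\ge y$.

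Let $g(p)=w(p,p)$, for $0<p\le T$, be the value on the cone of the solution from Proposition 3. Set $g(0)=0$, and $g(p)=g(T)$ for $p>T$. By (5) and (9), there is a constant $B$, independent of $T$, such that
$$|g(p)|\le B\,m(p),\qquad |g'(p)|\lesssim k(p)\quad(p\ne0,T). \tag{11}$$

Let $\Omega=\{r\ge|t|,\ r>0\}$. In null coordinates this is the quadrant $p,q\ge0$ without its vertex.

**Proposition 4.** *If $T$ is small, there is a continuous function $w$ on $\Omega$ such that*
$$w[p,q]=g(p)-\int_0^p\int_0^q\frac{w[p',q']^5}{(p'+q')^4}\,dq'\,dp'. \tag{12}$$
*It satisfies $|w|\le2B\,m(r)$. On $\{p,q>0,\ p\ne T\}$ it is $C^1$, solves (3), and satisfies*
$$|w_p|+|w_q|+\frac{|w|}r\lesssim k(r-|t|). \tag{13}$$

*Proof.* We use continuous functions on $\Omega$ with the norm $\sup_\Omega|w|/m(r)$. The rectangle in (12) lies in the triangle $\{p',q'\ge0,\ p'+q'\le r\}$. So by (10),
$$\int_0^p\int_0^q\frac{m(p'+q')^5}{(p'+q')^4}\,dq'\,dp'\le\int_0^r\frac{m(\rho)^5}{\rho^3}\,d\rho\lesssim T^{4\beta-2}\,m(r).$$
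Also $|g(p)|\le Bm(r)$, since $p\le r$. On the closed ball of radius $2B$, the right side of (12) therefore has norm at most $B+CT^{4\beta-2}$ and Lipschitz constant at most $CT^{4\beta-2}$. For small $T$ it has a fixed point.

Differentiating (12) gives
$$w_p=g'(p)-\int_0^q\frac{w[p,q']^5}{(p+q')^4}\,dq',\qquad w_q=-\int_0^p\frac{w[p',q]^5}{(p'+q)^4}\,dp'. \tag{14}$$
This proves the $C^1$ regularity and (3). By (10) and (11), we have $|w_p|\lesssim k(p)$, $|w_q|\lesssim k(q)$ and $|w|/r\lesssim k(r)$. Each of $p,q,r$ is at least $(r-|t|)/2$, so (13) follows. ∎

## 5. Proof of Theorem B

For $0<t<T$, define $w$ by Proposition 3 if $r\le t$, and by Proposition 4 if $r\ge t$. Both definitions give $g(t)$ on $r=t$. Put $u=w/r$.

Inside the cone, $u-U=h/r=O(rt^{\beta-2})$. Hence $u$ is continuous on $(0,T)\times\mathbb R^3$, and $u(t,0)=\lambda(t)^{1/2}$. It is $C^1$ away from the axis and the two cones $q=0$ and $p=T$.

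**Step 1: $u$ solves (1) in distributions.** First consider $r>0$. On each line $q=\text{const}$, the function $w$ is continuous and piecewise $C^1$. On each line $p=\text{const}\ne T$, the function $w_p$ is continuous across $q=0$, since both one-sided limits equal $g'(p)$ by (7) and (14). On either side of $q=0$ it satisfies $\partial_qw_p=-w^5/r^4$.

Integrating by parts against a test function, first in $p$ and then in $q$, gives (3) in distributions. So (1) holds for $x\ne0$.

The axis is removable because $u$ is locally bounded. Indeed, cutting off a test function in $|x|\lesssim\epsilon$ produces errors of size $O(\epsilon^{-2}\cdot\epsilon^3)$, which tend to $0$.

**Step 2: assertions 1 and 2.** If $|v|\lesssim r^{1/2}$, then
$$r^2\,\mathcal E(v/r)=\Big(v_r-\frac vr\Big)^2+v_t^2+\frac{v^6}{r^4}\lesssim v_p^2+v_q^2+\frac{v^2}{r^2}.$$
This applies to $v=h$ inside the cone, where $|h|\lesssim r^2t^{\beta-2}\le r^\beta\le r^{1/2}$. It also applies to $v=w$ outside the cone, where $|w|\lesssim m(r)\le r^{1/2}$. By (9) and (13),
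$$\begin{aligned}r^2\,\mathcal E(u-U)&\lesssim(t-r)^{2\beta-2}=k(t-r)^2&&\text{for }r<t,\\ r^2\,\mathcal E(u)&\lesssim k(r-t)^2&&\text{for }r>t.\end{aligned} \tag{15}$$
Integrating in $r$ and using (10) proves assertions 1 and 2.

**Step 3: $u$ is an energy solution.** Fix $t_1>0$ and let $t\in[t_1,T)$. Inside the cone, $U$ and its first derivatives are then bounded, and $k(t-r)\ge1$. By (15) and the bounds on $h$ and $w$,
$$r\,|\nabla_{t,x}u|\le C(t_1)\,k(|r-t|)\quad\text{for a.e. }r>0,\qquad |u|\le\frac{C(t_1)}{1+r}.$$
In particular $u(t)\in L^6$, and $u^5\in L^\infty_{\rm loc}((0,T);L^2)$. Since $u$ is continuous and piecewise $C^1$ with locally integrable first derivatives, these are also its distributional derivatives.

The derivatives are continuous off the lines $r=0$, $r=t$ and $r=2T-t$, and $k(|\cdot|)\in L^2(\mathbb R)$. Dominated convergence in the variable $r-t$, together with the continuity of translations in $L^2$, gives $(u,u_t)\in C((0,T);\dot H^1\times L^2)$.

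By (L), $u$ is an energy solution. Its energy is constant, because $\int u^5u_t\,dx=\frac{d}{dt}\frac16\int u^6dx$.

**Step 4: assertions 3 and 4.** By (4), $t\lambda(t)\gtrsim t^{1-2\beta}\to\infty$ as $t\to0$. Scaling and (5) then give
$$\int_{|x|<t}|\nabla U|^2\to\int_{\mathbb R^3}|\nabla W|^2,\qquad \int_{|x|<t}U^6\to\int_{\mathbb R^3}W^6,\qquad \int_{|x|<t}U_t^2\lesssim t^{2\beta-1}\to0 .$$
By assertion 1, the same three limits hold with $u$ in place of $U$. So the energy of $u$ in $|x|<t$ tends to $E(W,0)$. Assertion 3 now follows from assertion 2 and conservation of energy.

These bounds also show that $(u,u_t)$ is bounded in $\dot H^1\times L^2$. It has no limit there as $t\to0$, since a limit would force $\int_{|x|<t}|\nabla u|^2\to0$.

Finally, Proposition 4 defines $u$ on all of $\{|x|>|t|\}$. There $u$ is locally Lipschitz by (13), and it solves (1) as in Step 1. For $r>r_0$ and $|t|<r_0/2$, (13) gives $r|\nabla_{t,x}u|\lesssim k(r)$. By dominated convergence, $\nabla_{t,x}u(t)$ converges in $L^2(|x|>r_0)$ as $t\to0$.

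This proves Theorem B, and with it Theorem A. ∎
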